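\documentclass[10pt,a4paper,oneside]{amsproc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\AA{{\mathbb A}}
\def\FF{{\mathbb F}}
\def\PP{{\mathbb P}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}

\begin{document}

\title[Intersection points of lines and curves in three-space]{Maximum number of intersection points of lines and curves in three-space over an arbitrary field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Guth and Katz showed that $m$ lines in real three-space, at most $s$ of them on any plane or quadric, have $O(m^{3/2}+ms)$ intersection points. This fails in positive characteristic, where Koll\'ar obtained $O(m^{7/4})$ for $s=O(\sqrt m)$. We prove the bound $O(m^{5/3}+ms)$ over every field, and show that the exponent $5/3$ is optimal in every positive characteristic. The bound extends to curves of bounded degree, which gives a version of the theorem of Guth and Zahl with no restriction on the characteristic. In characteristic $p$ we also obtain $O(m^{3/2}+m^2/p+ms)$, which is sharp for $p^2\le m\le p^3$.
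\end{abstract}

\maketitle

\section{Introduction}

A set of $m$ lines in $\PP^3$ can have on the order of $m^2$ intersection points if it lies on a plane or a quadric. Confirming a conjecture of Elekes and Sharir \cite{ES}, Guth and Katz \cite[Theorem 2.10]{GK} proved that over the real numbers there are only $O(m^{3/2})$ intersection points when each plane and quadric contains $O(\sqrt m)$ of the lines. This is one of the two incidence theorems behind their work on the Erd\H{o}s distinct distances problem. It remains true in characteristic $p$ as long as $m<p^2$, see \cite{K2}. For larger $m$ it is false, because a Hermitian surface of degree $d$ contains about $d^4$ lines without being ruled. The role of these surfaces in incidence geometry is discussed in \cite{MT,EH,K2}. This leaves the following problem.

\begin{question}\label{question}
Consider $m$ lines in $\PP^3$ over an arbitrary field, at most $s$ of which lie on any plane or quadric. How many intersection points can they have? What happens for curves of bounded degree, at most $s$ of which lie on any surface of bounded degree?
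\end{question}

For lines and $s=O(\sqrt m)$, Koll\'ar \cite[Proposition 28]{K1} proved the bound $O(m^{7/4})$ over every field, and remarked that his methods seem to give only this exponent when $p<\sqrt m$. We know of no later improvement. When $s$ is bounded, the K\H{o}v\'ari--S\'os--Tur\'an theorem gives $O(m^{5/3})$, see \cite[Chapter 8]{G}, but that argument loses a power of $s$ as $s$ grows. Lu and Ng \cite{LN} obtained $O(m^{5/3}+mB)$ by graph-theoretic methods for lines with at most $B$ in any $3$-flat. In $\PP^3$ this hypothesis forces $B=m$.

For curves, Guth and Zahl \cite[Theorem 1.2]{GZ} proved the bound $O(m^{3/2}+ms)$ if the characteristic is zero or $m\le cp^2$, for a small constant $c$. More recently, the Szemer\'edi--Trotter theorem was extended to positive characteristic with an additional term depending on $p$ \cite{L,MX}. Pham, Shen, Tran and Xue \cite{PSTX} have treated points lying on three or more lines in space, again under a hypothesis of the form $m<cp^2$.

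Here we determine the exponent in both parts of Question \ref{question}. By Theorem \ref{main} and Corollary \ref{simple}, the number of intersection points is
$$O\bigl(m^{5/3}+ms\bigr)$$
over every field, with a constant that depends only on the degree of the curves. In characteristic $p>0$ it is also $O(m^{3/2}+m^2/p+ms)$. Both bounds remain valid if each point is counted once for every curve through it. Theorem \ref{sharp} shows that, for each fixed $p$ and $2\sqrt m\le s\le m$, the maximum for lines has order exactly $m^{5/3}+ms$.

The proofs in \cite{GK,K2,GZ} rely on a flecnode polynomial, which can vanish identically on a non-ruled surface of degree at least $p$. We replace it by a Wronskian of the polynomials of a fixed degree. On a surface of large degree $d$, this Wronskian has degree $O(d^2)$, is not identically zero, and vanishes wherever two of the curves cross (Theorem \ref{wronskian}). Wronskians in Hasse derivatives are familiar from the work of St\"ohr and Voloch on curves \cite{SV}; for Weierstrass loci in higher dimension see \cite{BK}. The combinatorial part of our proof follows the scheme of degree reduction and induction due to Guth and Katz.

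Section \ref{sec:prel} collects facts on degrees and Taylor expansions. The Wronskian is constructed in Section \ref{sec:surface}. In Section \ref{sec:general} we count crossings and then reduce tangencies to crossings. Section \ref{sec:main} contains the main theorem and the matching examples.

\section{Preliminaries}\label{sec:prel}

Throughout, $k$ is an algebraically closed field of characteristic $p\ge 0$. A configuration over any other field is regarded over its algebraic closure. Curves are always irreducible, and the degree of an affine variety is that of its projective closure. We put
$$\cQ=\{1,p,p^2,\dots\}\ \text{ if } p>0,\qquad \cQ=\{1\}\ \text{ if } p=0.$$
For a finite set $\cC$ of curves, let $r(P)$ be the number of its members through a point $P$, and let
$$I(\cC)=\sum_{P:\ r(P)\ge2} r(P).$$
This is an upper bound for the number of intersection points.

\subsection{Degrees and crossings}
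We use the following standard forms of B\'ezout's theorem, for which we refer to \cite[Chapters 8 and 12]{F} and \cite{H}.

\begin{proposition}\label{bezout}
Let $e\ge1$.
\begin{enumerate}
\item[(a)] A polynomial of degree at most $e$ that does not vanish on a curve $\gamma$ has at most $e\deg\gamma$ zeros on the normalization of $\gamma$, counted with multiplicity.
\item[(b)] For coprime $F,H\in k[x,y,z]$, the set $V(F,H)$ contains at most $\deg F\deg H$ curves.
\item[(c)] If an algebraic set in $\AA^N$ is defined by polynomials of degree at most $e$, then the degrees of its irreducible components sum to at most $e^N$.
\item[(d)] Let $W$ be irreducible of dimension $j$. Consider a rational map on $W$ whose coordinates are fractions with a common denominator, the numerators and the denominator having degree at most $e$. The closure of its image has degree at most $e^j\deg W$.
\item[(e)] An irreducible variety of degree at most $e$ is the zero set of a family of polynomials of degree at most $e$.
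\end{enumerate}
\end{proposition}

By (a) and (e), two distinct curves of degree at most $D$ have at most $D^2$ common points.

\begin{definition}
An \emph{arc} on a curve $\gamma\subset\AA^N$ at a point $P$ is an element $\varphi\in k[[t]]^N$ that satisfies the equations of $\gamma$, with $\varphi(0)=P$ and $\varphi'(0)\ne0$. Two curves \emph{cross} at $P$ if they have arcs $\varphi_1,\varphi_2$ at $P$ such that $\varphi_1'(0)$ and $\varphi_2'(0)$ are linearly independent.
\end{definition}

Two distinct lines cross at their common point, if they have one. For an arc $\varphi$ on $\gamma$, the variable $t$ is a local parameter on a branch of $\gamma$. So if a polynomial $f$ satisfies $\operatorname{ord}_t(f\circ\varphi)>\deg f\deg\gamma$, then $f$ vanishes on $\gamma$.

\subsection{Taylor expansions on a surface}\label{sec:taylor}
Let $X=V(F)\subset\AA^3$, where $F$ is irreducible of degree $d$. Since $k$ is perfect, some partial derivative of $F$ is nonzero, and we may assume that $F_z\neq0$. Then $F$ does not divide $F_z$, and $L=k(X)$ is a finite separable extension of $k(x,y)$. By Hensel's lemma there is a unique $k$-algebra homomorphism
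$$\tau:L\to L[[u,v]],\qquad \tau(x)=x+u,\quad \tau(y)=y+v,$$
such that $\tau(f)$ has constant term $f$ for all $f$. The coefficients of $\tau(f)$ are the Hasse derivatives of $f$. Let $\tau'$ be the same map written in new variables $u',v'$, and let it act on power series coefficientwise. Separability also gives
\begin{equation}\label{iterative}
\tau'(\tau(f))=\tau(f)(u+u',v+v'),
\end{equation}
since both sides are homomorphisms in $f$ that have constant term $f$ and agree on $x$ and $y$.

\begin{lemma}\label{height}
Let $f\in k[x,y,z]$ have degree at most $E$, and let $i+j=n$. The coefficient of $u^iv^j$ in $\tau(f)$ is of the form $h/F_z^{2n}$, where $h$ is a polynomial of degree at most $E+2nd$.
\end{lemma}

\begin{proof}
Write $\tau(z)(F_z^2u,F_z^2v)=z+F_zw$, where $w\in L[[u,v]]$ has no constant term. Let $F_{abc}$ denote the Hasse derivatives of the polynomial $F$. Expanding $F(x+F_z^2u,\,y+F_z^2v,\,z+F_zw)=0$ and dividing by $F_z^2$, we get
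$$w=-\sum_{2a+2b+c\ge2}F_{abc}\,F_z^{2a+2b+c-2}\,u^av^bw^c .$$
The coefficient of $u^av^bw^c$ here is a polynomial of degree at most $(2a+2b+c-1)d$.

We claim that the terms of degree $n$ in $w$ have polynomial coefficients of degree at most $(2n-1)d$. On the right, such a term arises from terms of $w$ of degrees $n_1,\dots,n_c$ with $a+b+\sum n_l=n$. Each $n_l$ is smaller than $n$, because $a+b\ge1$ or $c\ge2$. As $(2a+2b+c-1)+\sum(2n_l-1)=2n-1$, the claim follows by induction. This proves the lemma for $f=z$. It is clear for $x$ and $y$, and the general case follows by taking sums and products.
\end{proof}

Let $X^\circ$ be the set of points of $X$ where $F_z\ne0$. For $P\in X^\circ$ and a polynomial $f$, evaluating the coefficients of $\tau(f)$ at $P$ gives a series $\tau_P(f)\in k[[u,v]]$. This is the expansion of $f|_X$ in the local coordinates $u=x-x(P)$ and $v=y-y(P)$.

\subsection{An auxiliary function}
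Our bounds are expressed in terms of
\begin{equation}\label{phi}
\Phi(m)=\max_{q\in\cQ}\ \min\Bigl\{\frac mq,\ \sqrt{qm}\Bigr\},\qquad m\ge1.
\end{equation}

\begin{lemma}\label{phiprop}
\begin{enumerate}
\item[(a)] We have $\sqrt m\le\Phi(m)\le m^{2/3}$.
\item[(b)] If $p=0$ then $\Phi(m)=\sqrt m$. If $p>0$ then $\Phi(m)\le\max\{\sqrt m,\ m/p\}$.
\item[(c)] If $1\le m'\le m$, then $\Phi(m')\le\sqrt{m'/m}\ \Phi(m)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The term $q=1$ in \eqref{phi} equals $\sqrt m$, and every other term is at most $m/p$. Each term is at most $(m/q)^{1/3}(\sqrt{qm})^{2/3}=m^{2/3}$. Part (c) holds for each term separately.
\end{proof}

\section{Crossings on a surface of large degree}\label{sec:surface}

Fix $D\ge1$ and set
$$E=E(D)=6D^2-4,\qquad e=DE,\qquad M=\binom{E+3}{3}.$$
Note that $E(1)=2$. A direct computation gives
\begin{equation}\label{count}
M-(e+1)^2=\tfrac12E(2D-1)^2>0.
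\end{equation}
We keep the notation of Section \ref{sec:taylor} and assume that $d>E$.

Let $f_1,\dots,f_M$ be the monomials in $x,y,z$ of degree at most $E$, and consider the series
\begin{equation}\label{series}
\sum_{l=1}^M c_l\,\tau(f_l),\qquad c_l\in L.
\end{equation}
Let $\Lambda_n$ be the $L$-space formed by the degree $n$ parts of those series \eqref{series} that have order at least $n$. Let $J_n$ be the matrix whose $l$-th column lists the coefficients of $u^iv^j$ in $\tau(f_l)$ for $i+j\le n$. Then $\Lambda_n\cong\ker J_{n-1}/\ker J_n$, where $J_{-1}$ has no rows. Hence
\begin{equation}\label{rank}
\dim\Lambda_n=\operatorname{rank}J_n-\operatorname{rank}J_{n-1}.
\end{equation}
For $P\in X^\circ$ we define $\Lambda_n(P)$ and $J_n(P)$ in the same way, using $\tau_P$ and coefficients $c_l\in k$. They also satisfy \eqref{rank}.

For a binary form $g$, let $\partial^{(i,j)}g$ be the coefficient of $u'^{\,i}v'^{\,j}$ in $g(u+u',v+v')$. In characteristic zero the next lemma is a classical property of higher fundamental forms \cite{GH}. Its analogue for curves is the $p$-adic criterion for order sequences \cite{SV}.

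\begin{lemma}\label{closed}
If $g\in\Lambda_n$ and $i+j\le n$, then $\partial^{(i,j)}g\in\Lambda_{n-i-j}$.
\end{lemma}

\begin{proof}
Take a series \eqref{series} equal to $g$ plus terms of higher degree. Apply $\tau'$ to it, use \eqref{iterative}, and replace $(u,v)$ by $(u-u',v-v')$. The result is
$$\sum_l\tau'(c_l)\,\tau(f_l)(u,v)=g(u-u',v-v')+(\text{terms of total degree}>n).$$
The coefficient of $u'^{\,i}v'^{\,j}$ on the left is again a series \eqref{series}. On the right it equals $(-1)^{i+j}\partial^{(i,j)}g$ plus terms of degree greater than $n-i-j$.
\end{proof}

\begin{lemma}\label{orders}
\begin{enumerate}
\item[(a)] We have $\Lambda_n=0$ for $n>Ed$, and $\sum_n\dim\Lambda_n=M$.
\item[(b)] Suppose that $\Lambda_n\ne0$ for some $n>2e$, and let $\nu$ be the least such $n$. Then $\nu\le4e$ or $\nu\in\cQ$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) It suffices to show that the series \eqref{series} has order at most $Ed$ unless all $c_l$ vanish. Work over an algebraic closure of $L$, where $F$ remains irreducible. The generic point of $X$ becomes a smooth point $P_0$ of the surface $F=0$. The series \eqref{series} is the expansion at $P_0$ of the nonzero polynomial $f=\sum c_lf_l$ on this surface. We may assume that $f(P_0)=0$. Since $\deg f\le E<d$, the polynomials $f$ and $F$ are coprime, so a general plane through $P_0$ meets $V(f,F)$ in a finite set. The intersection multiplicity of the three surfaces at $P_0$ is at least the order of the series, and it is at most $Ed$ by B\'ezout's theorem.

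(b) Choose a nonzero $g\in\Lambda_\nu$, and let $Q$ be the largest element of $\cQ$ dividing all exponents of $u$ and $v$ in $g$. Since $\binom{Qa}{Q}=a$ in $k$, one of $\partial^{(Q,0)}g$ and $\partial^{(0,Q)}g$ is nonzero. Lemma \ref{closed} gives $\Lambda_{\nu-Q}\neq0$, so that $\nu-Q\le2e$. As $Q$ divides $\nu$, either $\nu=Q$ or $\nu\le2(\nu-Q)\le4e$.
\end{proof}

\begin{definition}
A point $P\in X^\circ$ is \emph{$\nu$-ordinary} if $\operatorname{rank}J_n(P)=\operatorname{rank}J_n$ for all $n\le\nu$.
\end{definition}

At such a point, $\dim_k\Lambda_n(P)=\dim_L\Lambda_n$ for $n\le\nu$.

\begin{lemma}\label{special}
Let $P$ be $\nu$-ordinary, let $n\le\nu$, and let $g\in\Lambda_n(P)$. Then $\partial^{(i,j)}g\in\Lambda_{n-i-j}(P)$ whenever $i+j\le n$.
\end{lemma}

\begin{proof}
Let $\cO\subset L$ be the local ring of $X$ at $P$. For $n\le\nu$, let $\overline\Lambda_n$ be the space obtained by evaluating at $P$ the coefficients of the forms in $\Lambda_n\cap\cO[u,v]$. By Lemma \ref{closed}, it is enough to prove that $\Lambda_n(P)=\overline\Lambda_n$.

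The matrix $J_{n-1}$ has entries in $\cO$, and some minor of size equal to its rank is a unit in $\cO$. By Cramer's rule, each vector in $\ker J_{n-1}(P)$ lifts to a vector in $\cO^M\cap\ker J_{n-1}$. Thus $\Lambda_n(P)\subseteq\overline\Lambda_n$. On the other hand, forms whose values at $P$ are linearly independent over $k$ are linearly independent over $L$. Therefore $\dim\overline\Lambda_n\le\dim\Lambda_n=\dim\Lambda_n(P)$.
\end{proof}

\begin{lemma}\label{box}
Suppose that two curves of degree at most $D$ on $X$ cross at a $\nu$-ordinary point $P$. Then, after a linear change of $u,v$, the forms in $\Lambda_n(P)$ with $n\le\nu$ involve only monomials $u^iv^j$ with $i\le e$ and $j\le e$.
\end{lemma}

\begin{proof}
A linear change of $u,v$ preserves the span of the derivatives of a given order of a form, so it preserves the conclusion of Lemma \ref{special}. We may therefore assume that the two arcs $\varphi_1,\varphi_2$ have tangent vectors $(1,0)$ and $(0,1)$ in the coordinates $u,v$.

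Let $g\in\Lambda_n(P)$ contain $u^iv^j$ with coefficient $c\ne0$. Then $\partial^{(0,j)}g\in\Lambda_i(P)$ contains $u^i$ with coefficient $c$. So there is a polynomial $f$ of degree at most $E$ such that $\tau_P(f)$ has order $i$ and contains the term $cu^i$. It follows that $f\circ\varphi_1$ has order exactly $i$. In particular $f$ does not vanish on the first curve, and hence $i\le DE=e$. The second curve gives $j\le e$ in the same way.
\end{proof}

The following theorem takes the place of the flecnode polynomial.

\begin{theorem}\label{wronskian}
Let $X=V(F)\subset\AA^3$ be an irreducible surface of degree $d>E$, and put $c_0=16Me$. There are $q\in\cQ$ with $q\le Ed$ and a polynomial $H$, not divisible by $F$, such that
\begin{enumerate}
\item[(a)] $\deg H\le c_0\,qd$;
\item[(b)] $H$ vanishes at every point where two curves of degree at most $D$ on $X$ cross.
\end{enumerate}
\end{theorem}

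\begin{proof}
We first choose $\nu$ so that no such crossing occurs at a $\nu$-ordinary point $P$.

\textbf{Case 1:} $\Lambda_n=0$ for all $n>2e$. Take $\nu=2e$. By Lemma \ref{orders}(a), the spaces $\Lambda_n(P)$ with $n\le\nu$ have total dimension $M$. A crossing at $P$ would give $M\le(e+1)^2$ by Lemma \ref{box}, contrary to \eqref{count}.

\textbf{Case 2:} $\Lambda_n\neq0$ for some $n>2e$. Let $\nu$ be the least such $n$. Then $\Lambda_\nu(P)\ne0$. Every monomial of degree $\nu$ has an exponent greater than $e$, so Lemma \ref{box} again rules out a crossing at $P$.

Put $q=1$ if $\nu\le4e$, and $q=\nu$ otherwise. Lemma \ref{orders} shows that $q\in\cQ$ and $q\le Ed$. In both cases $\nu\le4eq$.

Choose a basis of the row space of $J_0$ among its rows, extend it by rows of $J_1$ to a basis of the row space of $J_1$, and continue up to $J_\nu$. The chosen rows, at most $M$ in number, are linearly independent over $L$. Multiply the row belonging to $u^iv^j$ by $F_z^{2(i+j)}$. By Lemma \ref{height}, the entries are then represented by polynomials of degree at most $E+2\nu d$. Let $\Delta$ be a maximal minor of these rows that is nonzero on $X$, and put $H=F_z\Delta$. Then $F$ does not divide $H$, and
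$$\deg H\le d+M(E+2\nu d)\le4M\nu d\le c_0\,qd.$$
If $P\in X$ and $H(P)\ne0$, then $P\in X^\circ$ and the chosen rows remain independent at $P$. Since ranks cannot increase under evaluation, $P$ is $\nu$-ordinary. This proves (b).
\end{proof}

\section{General results on counting intersections}\label{sec:general}

\begin{definition}
A \emph{labelled graph} on a finite set $\cC$ of curves is a loopless multigraph $G$ with vertex set $\cC$, in which each edge is labelled by a common point of its two ends, and edges sharing a vertex have distinct labels. We call $G$ \emph{transversal} if the ends of each edge cross at its label. The number of edges is denoted by $\|G\|$. The \emph{valency} of a vertex is the number of edges containing it.
\end{definition}

If the curves have degree at most $D$, then two vertices are joined by at most $D^2$ edges. The next lemma is the degree reduction argument of \cite{GK}, which was extended to curves in \cite{GZ}. We prove the version that we need.

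\begin{lemma}\label{reduction}
Let $G$ be a labelled graph on $m$ curves of degree at most $D$ in $\AA^3$, with all valencies at least $a$. Let $\delta$ be an integer with $a\delta\ge48D^4m$ and $\delta>4\log(2m)$. Then some nonzero polynomial of degree at most $\delta$ vanishes on all the curves.
\end{lemma}

\begin{proof}
The polynomials of degree at most $\delta$ form a space of dimension greater than $\delta^3/6$. Vanishing on one curve imposes at most $D\delta+1\le2D\delta$ linear conditions. So any set of at most $\delta^2/(12D)$ of the curves lies on a surface of degree at most $\delta$, and we may assume that $m>\delta^2/(12D)$.

Select each curve independently with probability $\rho=\delta^2/(24Dm)$. With probability at least $1/2$, at most $\delta^2/(12D)$ curves are selected. Each vertex has at least $a/D^2$ distinct neighbours, so its expected number of selected neighbours is at least $\rho a/D^2\ge2D\delta$. By Chernoff's inequality, the probability that it has at most $D\delta$ selected neighbours is at most $\exp(-\delta/4)<1/(2m)$.

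Hence there is a selection that lies on a surface of degree at most $\delta$ and contains more than $D\delta$ neighbours of every vertex. Since the labels at a vertex are distinct, every curve meets this surface in more than $D\delta$ points, and so lies on it.
\end{proof}

\begin{proposition}\label{transversal}
For each $D\ge1$ there is a constant $K$, independent of $k$, with the following property. Let $G$ be a transversal labelled graph on $m\ge1$ curves of degree at most $D$ in $\AA^3$. If every irreducible surface of degree at most $E(D)$ contains at most $s$ of the curves, then
$$\|G\|\le m\bigl(K^2\Phi(m)+D^2s\bigr).$$
\end{proposition}

\begin{proof}
We take $K$ sufficiently large in terms of $D$. Fix $s$, and let $G$ be a counterexample with $m$ minimal. Write $\Phi=\Phi(m)$ and $a=K^2\Phi+D^2s$. Every valency exceeds $a$, since otherwise deleting a vertex would give a smaller counterexample.

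\textbf{Step 1: a surface containing all the curves.} Put $b=m/\Phi$. Valencies are at most $D^2m$, so $b\ge K^2/D^2$. Also $m\le b^3$ by Lemma \ref{phiprop}(a). For large $K$ it follows that
$$b/K\ge\sqrt b/D>4\log(2b^3)\ge4\log(2m).$$
Let $\delta=\lceil b/K\rceil$. Then $a\delta\ge Km$, so by Lemma \ref{reduction} the curves lie on a surface of degree at most $\delta$. As $m\le\Phi^2$, we have
\begin{equation}\label{delta}
\delta\le\frac{2m}{K\Phi}\le\frac{2\Phi}{K}.
\end{equation}

\textbf{Step 2: passing to one component.} Let $X_1,X_2,\dots$ be the irreducible components of this surface. Assign each curve to the first component containing it. Let $\gamma$ be assigned to $X_j$. An edge from $\gamma$ to a curve assigned to an earlier component has its label in $\gamma\cap(X_1\cup\dots\cup X_{j-1})$. This set has at most $D\delta\le\Phi$ points. So at most $m\Phi$ edges join curves assigned to different components.

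Consequently there are a component $X$ and a nonempty set $\cC'$ of $m'$ curves on $X$ such that the induced graph $G'$ satisfies
\begin{equation}\label{dense}
\|G'\|>(a-\Phi)\,m'.
\end{equation}
Choose $\cC'$ minimal with this property. Then all valencies in $G'$ exceed $a-\Phi$. Let $d=\deg X\le\delta$. If $d\le E$, then $m'\le s$ and the valencies are at most $D^2s<a-\Phi$. Hence $d>E$.

\textbf{Step 3: applying the Wronskian.} Let $q$ and $H$ be given by Theorem \ref{wronskian} for $X$. For $K>2E$, inequality \eqref{delta} gives $q\le E\delta<m/\Phi$, that is, $m/q>\Phi$. By the definition \eqref{phi} of $\Phi$, this forces $\sqrt{qm}\le\Phi$. Combining $q\le\Phi^2/m$ with \eqref{delta}, we find
$$\deg H\le c_0\,q\delta\le\frac{2c_0\Phi}{K},\qquad d\deg H\le c_0\,q\delta^2\le\frac{4c_0m}{K^2}.$$
The polynomial $H$ vanishes at all labels of $G'$. Each curve of $\cC'$ carries more than $a-\Phi\ge\Phi\ge D\deg H$ of them, and therefore lies on $V(H)$. Proposition \ref{bezout}(b) now gives $m'\le d\deg H\le m/4$.

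By Lemma \ref{phiprop}(c) we have $\Phi(m')\le\Phi/2$, so that
$$a-\Phi=(K^2-1)\Phi+D^2s\ge K^2\Phi(m')+D^2s.$$
In view of \eqref{dense}, the graph $G'$ is a smaller counterexample, a contradiction.
\end{proof}

Proposition \ref{transversal} suffices for lines. Curves of higher degree may be tangent to one another. As in \cite{ESZ}, we turn tangencies into crossings by using derivatives as additional coordinates. When $p$ divides the order of contact, this has to be combined with a Frobenius map. We first show how to return from a space of higher dimension to $\AA^3$.

\begin{lemma}\label{projection}
Let $\cC$ be a finite set of curves in $\AA^N$, where $N\ge3$, and let $E_1\ge1$. A general linear map $\pi:\AA^N\to\AA^3$ has the following properties.
\begin{enumerate}
\item[(a)] It maps the members of $\cC$ onto distinct curves of no larger degree. It is injective on a prescribed finite set and preserves finitely many prescribed crossings.
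\item[(b)] If the images of the curves in $\cB\subseteq\cC$ lie on a surface of degree at most $E_1$, then the curves in $\cB$ lie on an algebraic set of dimension at most $2$ whose components have total degree at most $E_1^N$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The projectivized kernel of a general $\pi$ has codimension $3$ in $\PP^{N-1}$, so it misses any prescribed closed set of directions of dimension at most $1$. We make it miss the points at infinity of the curves, so that $\pi$ is finite on each of them. We also make it miss the directions joining the prescribed points, and those spanned by the two tangent vectors at each prescribed crossing. Finally, for $\gamma\ne\gamma'$, we make it miss the directions from a fixed point of $\gamma\setminus\gamma'$ to the points of $\gamma'$. The degree bound is Proposition \ref{bezout}(d).

(b) For $\cB\subseteq\cC$, let $W_\cB$ be the common zero set of all polynomials of degree at most $E_1$ that vanish on the curves in $\cB$. Its components have total degree at most $E_1^N$. There are finitely many sets $\cB$, so a general $\pi$ is dominant on every component of dimension at least $3$ of every $W_\cB$. Suppose that a nonzero polynomial $h$ of degree at most $E_1$ vanishes on the images of the curves in $\cB$. Then $h\circ\pi$ vanishes on $W_\cB$, which therefore has no such component.
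\end{proof}

\begin{proposition}\label{general}
For each $D\ge1$ there is a constant $C$, independent of $k$, with the following property. Let $G$ be a labelled graph on $m\ge1$ curves of degree at most $D$ in $\AA^3$. If every irreducible surface of degree at most $C$ contains at most $s$ of the curves, then $\|G\|\le Cm(\Phi(m)+s)$.
\end{proposition}

\begin{proof}
\textbf{Step 1: the order of contact.} After a general linear change of coordinates, $dx\ne0$ on every curve $\gamma$, so $k(\gamma)$ is separable over $k(x)$. Thus $\gamma$ satisfies irreducible equations $f(x,y)=0$ and $g(x,z)=0$ of degree at most $D$, where $f_yg_z$ does not vanish identically on $\gamma$. For each $\gamma$, delete the edges at $\gamma$ whose label is a zero of $f_yg_z$. This removes at most $2D^2m$ edges.

Consider a remaining edge, with ends $\gamma_1,\gamma_2$ and label $P=(x_0,y_0,z_0)$. By Hensel's lemma, $\gamma_i$ is smooth at $P$ and has an arc $(x_0+t,\eta_i(t),\zeta_i(t))$ there. Let $n\ge1$ be the smaller of the orders of $\eta_1-\eta_2$ and $\zeta_1-\zeta_2$. Some polynomial of degree at most $D$ vanishes on $\gamma_2$ but not on $\gamma_1$. Its order along the first arc is at least $n$, so $n\le D^2$. It therefore suffices to bound the number of edges with a given value of $n$. Let $G_n$ be the graph that they form. Write $n=Qn'$, where $Q\in\cQ$ and $n'\ne0$ in $k$.

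\textbf{Step 2: lifting the curves.} On a curve $\gamma$, let $y^{(l)}$ and $z^{(l)}$ be the Hasse derivatives with respect to $x$. Form the Taylor polynomials
$$Y(T)=\sum_{l<n}y^{(l)}(T-x)^l,\qquad Z(T)=\sum_{l<n}z^{(l)}(T-x)^l$$
in $k(\gamma)[T]$. Identifying a polynomial in $T$ with its vector of coefficients, we obtain a rational map
$$\lambda_\gamma=(x^Q,Y,Z):\gamma\dashrightarrow\AA^N,\qquad N=2n+1.$$
Let $\hat\gamma$ be the closure of its image. Apply Lemma \ref{height} to the cylinders $V(f)$ and $V(g)$. It shows that the coordinates of $\lambda_\gamma$ have the common denominator $(f_yg_z)^{2n}$ and numerators of degree bounded in terms of $D$. Hence $\lambda_\gamma$ is defined at the labels of the remaining edges at $\gamma$. By Proposition \ref{bezout}(d), $\hat\gamma$ is a curve of degree at most some $D_1$ depending only on $D$.

Define a polynomial map $\psi:\AA^N\to\AA^3$ of degree at most $2n$ by
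$$\psi\Bigl(\xi,\ \sum Y_lT^l,\ \sum Z_lT^l\Bigr)=\Bigl(\xi,\ \sum Y_l^Q\xi^l,\ \sum Z_l^Q\xi^l\Bigr).$$
Since $Y(x)=y$ and $Z(x)=z$, we have
\begin{equation}\label{frob}
\psi\circ\lambda_\gamma=(x^Q,y^Q,z^Q).
\end{equation}
The right side is a bijection of $\AA^3$. Thus distinct curves have distinct lifts, and so do distinct points.

\textbf{Step 3: the lifts cross.} Take an edge of $G_n$, with notation as in Step 1. Evaluate $\lambda_{\gamma_i}$ along the arc $(x_0+w,\eta_i(w),\zeta_i(w))$, and put $\varepsilon=w^Q$ and $t=T-x_0$. The first coordinate becomes $x_0^Q+\varepsilon$. By Taylor's formula, $Y$ and $Z$ become the remainders of $\eta_i(t)$ and $\zeta_i(t)$ under Weierstrass division by
$$(t-w)^n=(t^Q-\varepsilon)^{n'}.$$
This division can be carried out in $k[[\varepsilon,t]]$, and the remainder is unique. So $Y$ and $Z$ have coefficients in $k[[\varepsilon]]$. We obtain an arc on $\hat\gamma_i$ with parameter $\varepsilon$, whose tangent vector has first coordinate $1$.

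Write $\eta_1-\eta_2=t^n\theta(t)$. Modulo $\varepsilon^2$ we have $(t^Q-\varepsilon)^{n'}\equiv t^n-n'\varepsilon t^{n-Q}$. Hence the remainder of $t^n\theta$ is congruent modulo $\varepsilon^2$ to the part of $n'\varepsilon\,t^{n-Q}\theta(t)$ of degree less than $n$ in $t$. It vanishes at $\varepsilon=0$, and its coefficient of $\varepsilon t^{n-Q}$ is $n'\theta(0)$. The same applies to $\zeta_1-\zeta_2$. By the choice of $n$, this coefficient is nonzero for at least one of the two differences.

So the two arcs start at the same point $\hat P$, and their tangent vectors are different. Both vectors have first coordinate $1$, so they are linearly independent. Replacing each $\gamma$ by $\hat\gamma$, and the label $P$ of each edge by the corresponding $\hat P$, therefore turns $G_n$ into a transversal labelled graph in $\AA^N$.

\textbf{Step 4: projecting.} Apply Lemma \ref{projection} to the curves $\hat\gamma$, with $E_1=E(D_1)$. We obtain a transversal labelled graph in $\AA^3$ with $m$ vertices and $\|G_n\|$ edges. Consider a set of curves $\gamma$ for which the $\pi(\hat\gamma)$ lie on one surface of degree at most $E_1$. The lifts $\hat\gamma$ lie on at most $E_1^N$ irreducible varieties of dimension at most $2$ and degree at most $E_1^N$. By Proposition \ref{bezout}(d) and (e), the image of each of these under $\psi$ lies on an irreducible surface of degree at most $4n^2E_1^N$.

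The preimage of such a surface under the map $(x^Q,y^Q,z^Q)$ is an irreducible surface of the same degree, obtained by taking $Q$-th roots of the coefficients of its equation. By \eqref{frob}, these preimages contain our curves $\gamma$. If $C\ge4n^2E_1^N$, there are thus at most $E_1^Ns$ such curves. Proposition \ref{transversal} for the degree $D_1$ gives
$$\|G_n\|\le m\bigl(K^2\Phi(m)+D_1^2E_1^Ns\bigr).$$
Summing over $n\le D^2$ and restoring the deleted edges proves the proposition.
\end{proof}

\section{Proof of the main bound and its sharpness}\label{sec:main}

The upper bound in Question \ref{question} now follows quickly.

\begin{theorem}\label{main}
For each $D\ge1$ there is a constant $C$, independent of $k$, with the following property. Let $\cC$ be a set of $m\ge1$ curves of degree at most $D$ in $\PP^3$. If every irreducible surface of degree at most $C$ contains at most $s$ of them, then
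$$I(\cC)\le Cm\bigl(\Phi(m)+s\bigr).$$
For $D=1$ the hypothesis is needed only for planes and irreducible quadrics.
\end{theorem}

\begin{proof}
Choose a plane at infinity that contains no curve of $\cC$ and no intersection point. At each intersection point $P$, form $\lfloor r(P)/2\rfloor$ disjoint pairs of curves through $P$, and join each pair by an edge labelled $P$. This gives a labelled graph $G$. Since $\lfloor r/2\rfloor\ge r/3$ for $r\ge2$, we have $I(\cC)\le3\|G\|$, and Proposition \ref{general} applies. If $D=1$, then $G$ is transversal and $E(1)=2$, so we may use Proposition \ref{transversal} instead.
\end{proof}

\begin{corollary}\label{simple}
In the situation of Theorem \ref{main},
$$I(\cC)\le C\bigl(m^{5/3}+ms\bigr)\qquad\text{and}\qquad I(\cC)\le C\Bigl(m^{3/2}+\frac{m^2}{p}+ms\Bigr),$$
where the term $m^2/p$ is omitted in characteristic zero.
\end{corollary}

\begin{proof}
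Combine Theorem \ref{main} with Lemma \ref{phiprop}(a) and (b).
\end{proof}

For the lower bound we use lines on a Hermitian surface \cite{BC}, as in \cite{MT,EH,K2}. The set of all its lines has only about $m^{5/4}$ intersection points, because many lines pass through each of them. We keep just two lines through each point.

\begin{proposition}\label{hermitian}
Let $q>1$ be a power of $p$, and let $h$ be an integer with $1\le h\le q^3$. There are $2h$ lines defined over $\FF_{q^2}$ that have at least $h^2/q$ intersection points, such that each surface of degree $j\le q$ contains at most $j(q+1)$ of them.
\end{proposition}

\begin{proof}
Let $S$ be the surface $z^q-z=xy^q-x^qy$. Its projective closure is smooth of degree $q+1$, so $S$ is irreducible. For $a\in\{0,1\}$, $b\in\FF_{q^2}$ and $c\in\FF_q$, consider the line
$$\ell_{a,b,c}=\{(t,\ at+b,\ c-b^qt):t\in k\}.$$
It lies on $S$, since both sides of the equation restrict to $b^qt-bt^q$. By Proposition \ref{bezout}(b), a surface of degree $j\le q$ contains at most $j(q+1)$ of these lines.

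For fixed $a$, the $q^3$ lines $\ell_{a,b,c}$ are pairwise disjoint in $\AA^3$, and each has $q^2$ points over $\FF_{q^2}$. The surface $S$ has at most $q^5$ affine points over $\FF_{q^2}$, as each pair $(x,y)$ allows at most $q$ values of $z$. So it has exactly $q^5$, and each lies on exactly one line with $a=0$ and one with $a=1$. Choose $h$ lines uniformly at random from each of the two families, independently. The expected number of these points that lie on two chosen lines is $q^5(h/q^3)^2=h^2/q$.
\end{proof}

\begin{theorem}\label{sharp}
Let $p>0$. Let $N(m,s)$ be the largest number of intersection points of a set of at most $m$ lines in $\PP^3$ over $k$, with at most $s$ on any plane or irreducible quadric. There are absolute constants $c,C>0$ such that
$$c\Bigl(\frac{m^{5/3}}{p}+ms\Bigr)\le N(m,s)\le C\bigl(m^{5/3}+ms\bigr)$$
whenever $m$ is sufficiently large in terms of $p$ and $s$ is an integer with $2\sqrt m\le s\le m$.
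\end{theorem}

\begin{proof}
The upper bound is Corollary \ref{simple}. For the lower bound, put $h=\lfloor m/2\rfloor$ and let $q$ be the least power of $p$ with $q^3\ge h$. Then $q\le pm^{1/3}$, so $2(q+1)\le s$ for large $m$. Proposition \ref{hermitian} gives $N(m,s)\ge h^2/(pm^{1/3})$.

Next take $\lfloor m/s\rfloor$ distinct planes and $s$ general lines in each. Any other plane or irreducible quadric contains at most two lines from each of these planes, hence at most $2m/s\le s$ in all. Thus $N(m,s)\ge\lfloor m/s\rfloor\binom s2$. The larger of the two lower bounds gives the claim.
\end{proof}

Proposition \ref{hermitian} controls the number of lines on every surface of degree at most $q$. So the exponent $5/3$ in Corollary \ref{simple} is optimal for every $D$ and every $p>0$.

\begin{remark}
Suppose that $q^3/p\le m\le q^3$ for some power $q>1$ of $p$. Then $\Phi(m)=m/q$ and $2(q+1)\le4\Phi(m)$. For such $m$, Proposition \ref{hermitian} shows that Theorem \ref{main} for lines is sharp up to a constant independent of $p$. In particular, the term $m^2/p$ is needed throughout the range $p^2\le m\le p^3$. For $m>p^3$ outside these ranges, Theorem \ref{sharp} determines the order of growth in $m$, but we do not know the best dependence of the constant on $p$.
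\end{remark}

\end{document}
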